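\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Minimax rates for sparse signal detection under arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize, up to universal constants, the nonasymptotic minimax separation rate for detecting an $s$-sparse mean in Gaussian noise with an arbitrary known covariance matrix. This extends the result of Kotekal and Gao for equicorrelated noise. The rate is given by a variational formula, which rests on a converse to the second moment method: for any set of alternatives, if the $\chi^2$-divergence from the null is large for every prior, then the set becomes detectable once it is dilated by any factor larger than $\sqrt2$. The constant $\sqrt2$ is optimal. This also removes the regularity hypothesis from a recent theorem of Abdalla, Paouris, and Vershynin on the worst-case detection radius. We evaluate the formula at all sparsity and correlation levels for every rank-one correlation pattern, which solves a problem left open by Kotekal and Gao, and for first-order autoregressive noise. New phase transitions appear in both models.
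\end{abstract}

\section{Introduction}

The minimax theory of testing a global null against sparse alternatives is well developed for independent Gaussian observations \cite{IS,Baraud,CCT}. Under dependence, progress has come one covariance structure at a time. Whitening the noise destroys the sparsity of the signal, so each structure has needed its own tests and its own priors. This paper treats all covariance matrices at once.

We observe
\begin{equation}\label{eq:model}
X\sim P_\theta:=N(\theta,\Sigma),
\end{equation}
where $\theta\in\R^p$ is unknown and $\Sigma$ is known and positive definite. For a nonempty set $\Theta\subset\R^p$, the minimax risk of testing $H_0:\theta=0$ against $H_1:\theta\in\Theta$ is
\[
\Risk(\Theta):=\inf_{\varphi}\Big\{P_0\{\varphi=1\}+\sup_{\theta\in\Theta}P_\theta\{\varphi=0\}\Big\},
\]
with the infimum over measurable $\varphi:\R^p\to\{0,1\}$. Sparse signal detection is the case
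\[
\Theta(p,s,\varepsilon):=\{\theta\in\R^p:\|\theta\|\ge\varepsilon,\ \|\theta\|_0\le s\},
\]
for which we abbreviate the risk to $\Risk(\varepsilon)$.

\begin{definition}
A quantity $\varepsilon^*=\varepsilon^*(\Sigma,s)$ is the minimax separation rate if, for each $\eta\in(0,1)$, there are $c_\eta,C_\eta>0$ depending on $\eta$ alone such that $\Risk(C\varepsilon^*)\le\eta$ for $C>C_\eta$ and $\Risk(c\varepsilon^*)\ge1-\eta$ for $0<c<c_\eta$.
\end{definition}

\subsection{Related work}

Throughout, put
\[
r(n,k):=k\log\Big(1+\frac{\sqrt n}{k}\Big).
\]
Collier, Comminges, and Tsybakov \cite{CCT} proved $\varepsilon^*(I_p,s)^2\asymp r(p,s)$. Without sparsity, $\varepsilon^*(\Sigma,p)^2\asymp\|\Sigma\|_F$; see \cite[Theorem 7]{LGS}. For the equicorrelated matrix $\Sigma=(1-\gamma)I_p+\gamma\mathbf 1_p\mathbf 1_p^\intercal$, the main theorem of Kotekal and Gao \cite{KG} can be written as
\begin{equation}\label{eq:KG}
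(\varepsilon^*)^2\asymp(1-\gamma)r(p,s)+\mathbf 1_{\{s>p/2\}}\Big[(1-\gamma)p\log\Big(1+\frac{\sqrt p}{p-s}\Big)\wedge(1-\gamma+\gamma p)\Big].
\end{equation}
They also treat equicorrelated groups of equal size. For $\Sigma=(1-\gamma)I_p+\gamma vv^\intercal$ with $\gamma<1$, they find the rate only when no $s$ coordinates carry more than a quarter of $\|v\|^2$. They leave open the remaining rank-one cases, autoregressive noise, and, as the most ambitious goal, a general $\Sigma$.

Chhor, Mukherjee, and Sen \cite{CMS} later solved the diagonal case. Wang, Yang, and Tsybakov \cite{WYT} studied the worst case over correlation matrices of bounded Frobenius norm, which does not determine the rate for a given matrix. Asymptotic detection boundaries under stationary noise are known for randomly placed signals \cite{HJ} and for a single bump \cite{EMPW}.

The closest work in generality is that of Abdalla, Paouris, and Vershynin \cite{APV}. They take $\Sigma=I_p$ and a subset $T$ of the unit sphere. Their detection radius $\varrho(T)$ is the smallest $t$ at which $0$ can be tested against $tT$ with both errors at most $0.1$. They introduce
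\begin{equation}\label{eq:kappa}
\kappa(T):=\inf_\pi\ \sup_{k\ge1}\Big(\frac{E|\ip{\theta}{\theta'}|^k}{k!}\Big)^{1/k},\qquad\theta,\theta'\overset{iid}{\sim}\pi,
\end{equation}
where $\pi$ ranges over probability measures on $T$. The second moment method gives $\varrho(T)\gtrsim\kappa(T)^{-1/2}$. They prove the reverse inequality under a regularity hypothesis, namely that every point of $T$ is visible to a counting test in a fixed orthonormal system. To our knowledge, no matching upper bound was known for general $T$ or general $\Sigma$.

\subsection{Main contributions}

Our main result is Theorem~\ref{thm:main}. For every $\Sigma$ and every $1\le s\le p$, the minimax separation rate is the solution $\psi$ of
\[
\inf_\pi E\cosh\big(\psi^2\,\theta^\intercal\Sigma^{-1}\theta'\big)=2,
\]
where $\theta,\theta'$ are independent draws from a prior $\pi$ on $s$-sparse unit vectors. The lower bound is classical. The content of the theorem is that a matching test always exists. The other results explain and apply this fact.

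\begin{itemize}
\item \textbf{The second moment method is tight.} For any set of alternatives, it locates the detection threshold to within a factor $\sqrt2$. The R\'enyi divergence of order $q>1$ locates it to within $\sqrt q$, and these factors are optimal (Theorem~\ref{thm:renyi} and Proposition~\ref{prop:sharp}). In particular $\varrho(T)\asymp\kappa(T)^{-1/2}$ for every $T$.
\item \textbf{Rank-one correlation.} For every $v$, $s$, and $\gamma$, we reduce the rate to a scalar equation in the ordered coordinates of $v$ (Theorem~\ref{thm:rankone}). The case $v=\mathbf 1_p$ is \eqref{eq:KG}.
\item \textbf{Autoregressive correlation.} For $\Sigma_{ij}=\gamma^{|i-j|}$ we give the rate in closed form (Theorem~\ref{thm:ar}). It has phase transitions at $s=1/(1-\gamma)$ and $s=\sqrt{p/(1-\gamma)}$.
\end{itemize}
For general $\Sigma$, the variational formula cannot be replaced by one that is computable in polynomial time unless $\mathrm P=\mathrm{NP}$ (Remark~\ref{rem:hard}).

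\subsection{Notation}

The constants in $\lesssim,\gtrsim,\asymp$ are universal unless stated otherwise. We write $\|\cdot\|$ for the Euclidean and operator norms, $[p]:=\{1,\dots,p\}$, and $\ip xy_\Sigma:=x^\intercal\Sigma^{-1}y$. We write $\|x\|_{(k)}:=\max_{|S|\le k}\|x_S\|$. From now on a \emph{prior} is a finitely supported probability measure, and a prime denotes an independent copy. The likelihood ratios are $L_\theta:=dP_\theta/dP_0$ and $L_\pi:=\int L_\theta\,\pi(d\theta)$. A direct computation \cite{IS} gives $E_0L_\pi^2=E\exp\ip{\theta}{\theta'}_\Sigma$. The function $r(n,k)$ increases in both arguments, and it changes by a bounded factor when they do.

\section{General covariance}\label{sec:general}

\subsection{Arbitrary alternatives}

For a nonempty $\Theta\subset\R^p$ and $q>1$, define
\[
D_q(\Theta):=\inf_\pi\frac{\log E_0L_\pi^q}{q-1},\qquad D_1(\Theta):=\inf_\pi E_0[L_\pi\log L_\pi],
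\]
where $\pi$ ranges over priors on $\Theta$. Thus $e^{D_2(\Theta)}$ is the smallest attainable second moment.

\begin{theorem}\label{thm:renyi}
If $\Theta\subset\R^p$ is nonempty, $q\ge1$, and $a>\sqrt q$, then
\[
\Risk(\Theta)\ge\tfrac12e^{-D_q(\Theta)}\qquad\text{and}\qquad\Risk(a\Theta)\le2\exp\Big(-\Big(1-\frac q{a^2}\Big)D_q(\Theta)\Big).
\]
\end{theorem}

The first inequality is standard. For the second, convex duality gives a function $f$ with small norm under the null and large mean under every alternative. A related use of duality for estimating functionals appears in \cite{PW}. A large mean does not by itself give power, because it may come from a rare event. We therefore smooth a power of $f$ with the Ornstein--Uhlenbeck kernel. Wang's Harnack inequality \cite{Wang} and Maurey's concentration argument \cite{Maurey} then show that the smoothed statistic is large with high probability. Ornstein--Uhlenbeck smoothing was used for information-theoretic converses in \cite{LHV}.

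The second moment method is known to lose a factor $\sqrt2$ in particular models; see for example \cite{PWB}. Theorem~\ref{thm:renyi} shows that, once the prior is optimized, it never loses more. The next proposition records that the loss does occur, for every $q$.

\begin{proposition}[Optimality of the constant]\label{prop:sharp}
Let $q>1$ and $0<a<\sqrt q$. With $\Sigma=I_p$, there are sets $\Theta_p$ of $1$-sparse vectors such that $D_q(\Theta_p)\to\infty$ and $\Risk(a\Theta_p)\to1$ as $p\to\infty$.
\end{proposition}

\begin{remark}[Sharp detection boundaries]
Take $q=1$ and any sequence of problems $(\Sigma_n,\Theta_n)$. If $\Risk(\Theta_n)\to0$, then $D_1(\Theta_n)\to\infty$. Conversely, if $D_1(\Theta_n)\to\infty$, then $\Risk(a\Theta_n)\to0$ for every fixed $a>1$. So the Kullback--Leibler divergence determines the boundary of consistent detection, including its leading constant.
\end{remark}

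\begin{remark}[The test]
Suppose a prior $\pi$ attains $D_2(\Theta)$. By first-order optimality, one can take $f=L_\pi/(E_0L_\pi^2)^{1/2}$ in the proof. The test for $2\Theta$ then rejects for large values of
\[
E_{\theta,\theta'\sim\pi}\Big[e^{\ip{\theta}{\theta'}_\Sigma}L_{(\theta+\theta')/2}(X)\Big].
\]
It is the likelihood ratio test for the midpoint of two draws from $\pi$, reweighted by their overlap.
\end{remark}

\begin{corollary}\label{cor:apv}
Every nonempty subset $T$ of the unit sphere satisfies $\varrho(T)\le80\,\kappa(T)^{-1/2}$. Combined with the lower bound of \cite{APV}, this gives $\varrho(T)\asymp\kappa(T)^{-1/2}$.
\end{corollary}

\subsection{Sparse alternatives}

For $\varepsilon\ge0$, set
\begin{equation}\label{eq:M}
M(\varepsilon):=\inf_\pi E\cosh\big(\varepsilon^2\ip{\theta}{\theta'}_\Sigma\big),
\end{equation}
where $\pi$ ranges over priors on $\{\theta:\|\theta\|=1,\ \|\theta\|_0\le s\}$.

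\begin{theorem}\label{thm:main}
Let $\Sigma$ be positive definite and $1\le s\le p$. The equation $M(\psi)=2$ has a unique solution $\psi=\psi(\Sigma,s)>0$, and
\[
\Risk(c\psi)\ge1-\frac{c^2}2\quad\text{for }0<c\le1,\qquad\Risk(C\psi)\le2^{1-C^2/8}\quad\text{for }C\ge2.
\]
In particular, $\varepsilon^*(\Sigma,s)\asymp\psi(\Sigma,s)$.
\end{theorem}

To bound the rate from above, it now suffices to show that every prior has a large second moment. No test needs to be constructed. This is how the next two sections proceed.

\begin{remark}[Other norms and singular covariance]
The proof uses only that the set of directions in \eqref{eq:M} is compact, symmetric, and does not contain $0$. It therefore applies to separation in any norm, and to other structural constraints. If $\Sigma$ is singular, the event $X\notin\operatorname{range}(\Sigma)$ detects every $\theta\notin\operatorname{range}(\Sigma)$ without error. The theorem then holds with the pseudoinverse and with priors on $\operatorname{range}(\Sigma)$. The rate is $0$ if that range contains no $s$-sparse unit vector.
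\end{remark}

\begin{remark}[Computation]\label{rem:hard}
It is NP-hard to decide whether an integer matrix $A$ has a nonzero $s$-sparse vector in its kernel \cite{TP}. Let $\Sigma^{-1}=A^\intercal A+\lambda I_p$ with $\lambda>0$. If such a vector exists, a point mass in \eqref{eq:M} gives $\psi^2\ge1/\lambda$. If not, every $s\times s$ principal minor of $A^\intercal A$ is at least $1$. Then $\ip\theta\theta_\Sigma\ge\|A\|_F^{-2s}$ on $s$-sparse unit vectors, and \eqref{eq:trace} below gives $\psi^2\le\sqrt{2p}\,\|A\|_F^{2s}$. A value of $\lambda$ with polynomially many bits separates the two cases by any given constant factor. So approximating $\varepsilon^*(\Sigma,s)$ within a constant factor is NP-hard.
\end{remark}

\section{Rank-one correlation}\label{sec:rankone}

Let $\Sigma=(1-\gamma)I_p+\gamma vv^\intercal$ with $\|v\|=\sqrt p$ and $\gamma\in[0,1)$. The case $\gamma=1$ is settled in \cite{KG}. Let $u_1\ge\dots\ge u_p\ge0$ be the numbers $|v_i|/\sqrt p$ in decreasing order, and put $h(x):=\cosh(x^2)-1$. For $t,m>0$, with the convention $1/0=\infty$, define
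\[
H(t,m):=\sum_{i\le s}\min\Big\{\frac12,\frac1{m\,h(tu_i)}\Big\},\qquad G(t,m):=\sum_{i>s}\min\big\{1,\ (mt^4u_i^4)^{1/3},\ mt^2u_i^2\big\}.
\]
Let $m(t)$ be the unique positive solution of $H(t,m)=m$, and set
\[
\tau=\tau(v,s):=\sup\{t>0:G(t,m(t))\le m(t)\}\in[1,\infty].
\]
The function $H$ is nonincreasing in both arguments. The ratio $G/m$ is nondecreasing in $t$ and nonincreasing in $m$. Hence $G(t,m(t))/m(t)$ is nondecreasing in $t$, and $\tau$ is the point where it crosses $1$. Also, $t\le\tau$ whenever $G(t,m)\le m\le H(t,m)$ for some $m>0$.

\begin{theorem}\label{thm:rankone}
If $1\le s\le p$, $\gamma\in[0,1)$, and $\|v\|=\sqrt p$, then
\[
\varepsilon^*(\Sigma,s)^2\asymp(1-\gamma)\,r(p,s)+\big[(1-\gamma)\,\tau(v,s)^2\big]\wedge(1-\gamma+\gamma p).
\]
\end{theorem}

Here is the meaning of $\tau$. A multiple $tu$ of the leading eigenvector is hidden by the random effect when $t^2\lesssim1-\gamma+\gamma p$. A sparse signal can imitate $tu$ only if their difference is undetectable. That difference equals $tu_i$ at every coordinate outside the support. The best strategy starts with the support on the $s$ largest coordinates of $u$. It then vacates about $m$ of them at random and spends the freed positions on the smaller coordinates, in order to cancel their mean. The condition $m\le H$ says that the vacancies go unnoticed. The condition $G\le m$ says that $m$ positions are enough. The construction combines the mean shift of \cite{KG} with non-identically distributed Bernoulli supports, as in \cite{CMS}.

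Write $\bar\psi^2$ for the right-hand side in Theorem~\ref{thm:rankone}. By Theorem~\ref{thm:main}, it suffices to prove the next two propositions.

\begin{proposition}[Upper bound]\label{prop:up}
In the setting of Theorem~\ref{thm:rankone}, $\psi(\Sigma,s)\lesssim\bar\psi$.
\end{proposition}

\begin{proposition}[Lower bound]\label{prop:low}
In the setting of Theorem~\ref{thm:rankone}, $\psi(\Sigma,s)\gtrsim\bar\psi$.
\end{proposition}

\begin{remark}[Recovering equicorrelation]
Let $v=\mathbf 1_p$ and $x=t/\sqrt p$. Then $m(t)=(s/2)\wedge\sqrt{s/h(x)}$. The inequality $G\le m$ holds exactly when $p-s\le m$, or $(p-s)^3x^4\le m^2$, or $(p-s)x^2\le1$. For $s<2p/3$ the first is impossible, and the others give $\tau^2\lesssim1+s/\sqrt p\lesssim r(p,s)$. For $s\ge2p/3$ the first dominates, and $\tau^2\asymp p\log(1+\sqrt p/(p-s))$. This is \eqref{eq:KG}.
\end{remark}

\begin{corollary}[Power-law patterns]\label{cor:power}
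Let $|v_i|$ be proportional to $i^{-\alpha}$ and let $s\le p/2$. With constants depending only on $\alpha$,
\[
\tau(v,s)^2\asymp\begin{cases}s\,(s^2\wedge p)^{2\alpha-3/2}&\text{if }1/2<\alpha<3/4,\\ s^{2\alpha-1/2}&\text{if }\alpha>3/4.\end{cases}
\]
\end{corollary}

\begin{remark}[New phase transitions]
For these patterns, the result of \cite{KG} covers only bounded $s$. Fix $\gamma\in(0,1)$. If $1/2<\alpha<3/4$, the random effect does not affect the rate until $s\asymp p^{2-2\alpha}$. If $\alpha>3/4$, it dominates the rate once $s$ exceeds a power of $\log p$.
\end{remark}

\section{Autoregressive correlation}\label{sec:ar}

Let $\Sigma_{ij}=\gamma^{|i-j|}$ with $\gamma\in[0,1)$, and write $\delta:=1-\gamma$. For $s=p$, the known rate is $(\varepsilon^*)^2\asymp\|\Sigma\|_F\asymp\sqrt{p(p\wedge\delta^{-1})}$. The next theorem covers all other sparsity levels.

\begin{theorem}\label{thm:ar}
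If $1\le s<p$ and $\gamma\in[0,1)$, then
\[
\varepsilon^*(\Sigma,s)^2\asymp\begin{cases}\delta s^2\log\big(1+\frac ps\big)&\text{if }s\le1/\delta,\\[2pt] s\log\big(1+\frac p{\delta s^2}\big)&\text{if }1/\delta<s<\sqrt{p/\delta},\\[2pt] \sqrt{p/\delta}&\text{if }s\ge\sqrt{p/\delta}.\end{cases}
\]
\end{theorem}

\begin{remark}[Comparison with independent noise]
The hardest signals are smooth bumps of width $s\wedge\delta^{-1}$. For $s\le p^{1/3}$, correlation improves the order of the rate exactly when $\delta s\to0$. For $s\ge\sqrt{p/\delta}$, it worsens the squared rate by the factor $\delta^{-1/2}$. When $\delta p\to0$, the squared rate jumps from $\delta p^2$ at $s=p-1$ to $p$ at $s=p$.
\end{remark}

\section{Discussion}

Theorem~\ref{thm:main} assumes that $\Sigma$ and $s$ are known, and its test need not be computationally efficient. We have not evaluated $\psi$ in closed form for a general low-rank perturbation of the identity. Corollary~\ref{cor:apv} identifies $\kappa(T)$ as the right functional for every set. Describing $\kappa(T)$ in purely geometric terms, as asked in \cite{APV}, remains open. It would also be useful to have a version of Theorem~\ref{thm:renyi} for composite null hypotheses, which arise when the covariance is unknown.

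\section{Proofs}

\subsection{Proofs of results in Section~\ref{sec:general}}

\begin{proof}[Proof of Theorem~\ref{thm:renyi}]
For any test and any prior, the Bretagnolle--Huber inequality \cite[Lemma 2.6]{Tsy} bounds the sum of the errors from below by $\frac12\exp(-E_0[L_\pi\log L_\pi])$. By Jensen's inequality, $D_1\le D_q$. This proves the first claim. It also shows that the second claim for $q=1$ follows from the case $q>1$ by letting $q\downarrow1$.

So let $q>1$, $q^*:=q/(q-1)$, and $D:=D_q(\Theta)$. We may assume $D>0$ and, after a linear change of variables, $\Sigma=I_p$.

\textbf{Step 1: duality.} Put $K:=\inf_\pi\|L_\pi\|_{L^q(P_0)}=e^{D/q^*}$. The convex set of all $L_\pi$ is disjoint from the open ball of radius $K$ in $L^q(P_0)$. By the Hahn--Banach theorem, there is $f$ with $E_0|f|^{q^*}=1$ and $E_0[fL_\pi]\ge K$ for all $\pi$. Replacing $f$ by $|f|$, we get $f\ge0$ and
\begin{equation}\label{eq:dual}
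E_0f^{q^*}=1,\qquad E_\theta f\ge K\quad\text{for all }\theta\in\Theta.
\end{equation}

\textbf{Step 2: the test.} Let $Q_x:=N(x/a,(1-a^{-2})I_p)$. If $X\sim P_{a\theta}$ and $Y\mid X\sim Q_X$, then $Y\sim P_\theta$. Define
\[
S(x):=\int f^{q^*}dQ_x,\qquad\alpha:=\exp\big(-(1-q/a^2)D\big),\qquad\varphi:=\mathbf 1_{\{S(X)>1/\alpha\}}.
\]
Since $E_0S=1$, Markov's inequality bounds the type I error by $\alpha<1$. The acceptance region $B:=\{S\le1/\alpha\}$ is therefore nonempty. It is closed by Fatou's lemma.

\textbf{Step 3: type II error.} Put $b:=(q-1)/(a^2-1)\in(0,1)$. For all $x,y\in\R^p$, H\"older's inequality gives the Harnack inequality
\[
\int f\,dQ_x\le S(y)^{1/q^*}\Big\|\frac{dQ_x}{dQ_y}\Big\|_{L^q(Q_y)}=S(y)^{1/q^*}\exp\Big(\frac b2\|x-y\|^2\Big).
\]
Optimize over $y\in B$, and then average over $x\sim P_{a\theta}$ for some $\theta\in\Theta$. Write $\beta:=P_{a\theta}(B)$ for the type II error. By \eqref{eq:dual} and Lemma~\ref{lem:maurey},
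\[
K\le E_\theta f\le\alpha^{-1/q^*}E_{a\theta}\exp\Big(\frac b2\operatorname{dist}(X,B)^2\Big)\le\alpha^{-1/q^*}\beta^{-b/(1-b)}.
\]
Since $b/(1-b)=(q-1)/(a^2-q)$, taking logarithms and multiplying by $q^*$ gives
\[
D\le\log\frac1\alpha+\frac q{a^2-q}\log\frac1\beta.
\]
With our choice of $\alpha$, this says $\beta\le\alpha$. Hence $\Risk(a\Theta)\le2\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Choose $\lambda\in(a^2/q,1)$. Let $\Theta_p:=\{\mu e_1,\dots,\mu e_p\}$ with $a^2\mu^2=2\lambda\log p$. Every prior with weights $\pi_i$ satisfies
\[
E_0L_\pi^q\ge\sum_i\pi_i^qe^{q(q-1)\mu^2/2}\ge p^{1-q}e^{q(q-1)\mu^2/2}.
\]
Thus $D_q(\Theta_p)\ge(q\lambda/a^2-1)\log p\to\infty$.

Now let $\pi$ be uniform on $a\Theta_p$, so that $L_\pi$ is an average of $p$ independent variables of mean one under $P_0$. Fix $w\in(1,2]$ with $w\lambda<1$. The inequality of von Bahr and Esseen \cite{vBE} states that $E|\sum_i\xi_i|^w\le2\sum_iE|\xi_i|^w$ for independent centered variables. It yields
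\[
E_0|L_\pi-1|^w\le2^{w+1}p^{1-w}E_0L_{a\mu e_1}^w=2^{w+1}p^{(w-1)(w\lambda-1)}\to0.
\]
Therefore $\Risk(a\Theta_p)\ge1-\frac12E_0|L_\pi-1|\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apv}]
Write $\kappa=\kappa(T)$, which is positive by \eqref{eq:trace}, and let $t^2:=1600/\kappa$. Take any prior on $T$ and put $\xi:=\ip\theta{\theta'}$. By \eqref{eq:kappa}, there is $k\ge1$ with $E|\xi|^k/k!\ge(\kappa/2)^k$. The odd moments of $\xi$ are nonnegative by Lemma~\ref{lem:moments}, so
\[
Ee^{t^2\xi}\ge E\cosh(t^2\xi)\ge\tfrac12Ee^{t^2|\xi|}\ge\tfrac12\,800^k\ge400.
\]
The test in Theorem~\ref{thm:renyi} with $q=a=2$ therefore has both errors at most $1/20$ against $2tT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that, for $\varepsilon>0$,
\begin{equation}\label{eq:MD}
M(\varepsilon)=\exp D_2(\Theta(p,s,\varepsilon)).
\end{equation}
For a prior on $\Theta(p,s,\varepsilon)$, Lemma~\ref{lem:moments} gives $E\exp\ip\theta{\theta'}_\Sigma\ge E\cosh\ip\theta{\theta'}_\Sigma$. The right-hand side does not increase if $\theta$ is replaced by $\varepsilon\theta/\|\theta\|$, so it is at least $M(\varepsilon)$. Conversely, take a prior on $s$-sparse unit vectors and multiply it by $\varepsilon$ and by an independent random sign. The second moment of the result is the expectation in \eqref{eq:M}. This proves \eqref{eq:MD}.

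For $\lambda\ge1$, convexity of $\log\cosh$ gives $\cosh(\lambda x)\ge\cosh(x)^\lambda$. Jensen's inequality and the power series of $\cosh$ then give
\begin{equation}\label{eq:scale}
M(C\varepsilon)\ge M(\varepsilon)^{C^2}\quad(C\ge1),\qquad M(c\varepsilon)-1\le c^4(M(\varepsilon)-1)\quad(0\le c\le1).
\end{equation}
The overlaps in \eqref{eq:M} are bounded by $\|\Sigma^{-1}\|$, so $M$ is continuous. By \eqref{eq:trace}, $M(\varepsilon)>1=M(0)$ for $\varepsilon>0$. With \eqref{eq:scale}, this shows that $M$ increases strictly to infinity. So $\psi$ exists and is unique.

For any prior on the alternative, the risk is at least $1-\frac12E_0|L_\pi-1|\ge1-\frac12(E_0L_\pi^2-1)^{1/2}$. By \eqref{eq:MD} and \eqref{eq:scale}, this gives $\Risk(c\psi)\ge1-c^2/2$. Finally, $\Theta(p,s,C\psi)=2\Theta(p,s,C\psi/2)$. Theorem~\ref{thm:renyi} with $q=a=2$ and \eqref{eq:scale} give
\[
\Risk(C\psi)\le2M(C\psi/2)^{-1/2}\le2^{1-C^2/8}.\qedhere
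\]
\end{proof}

\subsection{Key results for evaluating the rate}

By definition of $\psi$, there is a prior satisfying
\begin{equation}\label{eq:hard}
\|\theta\|=\psi,\qquad\|\theta\|_0\le s,\qquad E\cosh\ip\theta{\theta'}_\Sigma\le3.
\end{equation}
All our upper bounds on $\psi$ come from studying this prior. The moment computation in the next lemma is the one used in \cite{APV} for $\Sigma=I_p$.

\begin{lemma}\label{lem:topk}
Let $\theta$ satisfy \eqref{eq:hard}, and let $B\in\R^{n\times p}$ satisfy $\|B\Sigma B^\intercal\|\le\sigma^2$. Then $E\cosh(\ip{B\theta}{B\theta'}/\sigma^2)\le3$, and $E\|B\theta\|_{(k)}^2\lesssim\sigma^2r(n,k)$ for every integer $k\ge1$.
\end{lemma}

\begin{proof}
The vector $y:=B\theta/\sigma$ is the image of $\Sigma^{-1/2}\theta$ under a contraction, so the first claim follows from Lemma~\ref{lem:moments}. For $j\ge1$, the same lemma gives $\sum_i(Ey_i^{2j})^2\le3(2j)!$. Hence $\sum_iEy_i^{2j}\le\sqrt{3n}\,(2j)^j$. H\"older's inequality gives $\|y\|_{(k)}^{2j}\le k^{j-1}\sum_iy_i^{2j}$, and so
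\[
E\|y\|_{(k)}^2\le2jk\big(\sqrt{3n}/k\big)^{1/j}.
\]
Take $j=1$ if $k\ge\sqrt n$, and $j=\lceil\log(1+\sqrt n/k)\rceil$ otherwise.
\end{proof}

Part (ii) of the next lemma uses the prior of \cite{Baraud,CCT}.

\begin{lemma}\label{lem:lower}
\textup{(i)} If a prior on $\Theta(p,s,\varepsilon)$ has $E\exp\ip\theta{\theta'}_\Sigma\le K$ with $K\ge2$, then $\psi^2\ge\varepsilon^2/\log_2K$.

\textup{(ii)} Let $g_1,\dots,g_n$ be unit vectors with disjoint supports of size at most $L$, such that $\ip{g_i}{g_j}_\Sigma\le\sigma^{-2}\mathbf 1_{\{i=j\}}$. If $1\le k\le n$ is an integer with $kL\le s$, then $\psi^2\gtrsim\sigma^2r(n,k)$.
\end{lemma}

\begin{proof}
If $\varepsilon>\psi$, then \eqref{eq:MD} and \eqref{eq:scale} give $2^{\varepsilon^2/\psi^2}\le M(\varepsilon)\le K$. This proves (i).

For (ii), let $k_0:=k\wedge\lfloor\sqrt n\rfloor$ and $\lambda:=\log(1+n/k_0^2)$. Put $\theta:=\sigma\sqrt\lambda\sum_{i\in S}g_i$, where $S$ is a uniform subset of $[n]$ of size $k_0$. Then $\theta$ is $s$-sparse and $\|\theta\|^2=\sigma^2k_0\lambda\gtrsim\sigma^2r(n,k)$. The standard comparison of hypergeometric and binomial laws (see \cite{CCT}) gives
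\[
E\exp\ip\theta{\theta'}_\Sigma\le Ee^{\lambda|S\cap S'|}\le\Big(1+\frac{k_0}n(e^\lambda-1)\Big)^{k_0}\le e.
\]
Now apply (i).
\end{proof}

\subsection{Proofs of results in Section~\ref{sec:rankone}}

Permuting coordinates and changing their signs does not affect the problem. Dividing $\Sigma$ by $1-\gamma$ divides $\psi^2$ by $1-\gamma$. We may therefore assume
\[
\Sigma=I_p+(\Lambda-1)uu^\intercal,\qquad\Lambda:=\frac{1-\gamma+\gamma p}{1-\gamma}\ge1,\qquad u=(u_1,\dots,u_p).
\]
Then $\ip xy_\Sigma=\ip xy-(1-\Lambda^{-1})\ip ux\ip uy$, and the goal is $\psi^2\asymp r(p,s)+\tau^2\wedge\Lambda$. Once $t$ is fixed, we write $a_i:=tu_i$ and $m:=m(t)$, and we let $G_i$ be the $i$th summand of $G(t,m)$.

\subsubsection{Upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
Let $\theta$ satisfy \eqref{eq:hard}. Put $\xi:=\ip u\theta$ and $w:=\theta-\xi u$. Lemma~\ref{lem:topk}, applied with $B=I_p-uu^\intercal$ and with $B=u^\intercal$, gives
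\[
E\cosh\ip w{w'}\le3,\qquad E\|w\|_{(s)}^2\lesssim r(p,s),\qquad E\xi^2\lesssim\Lambda.
\]
Since $\theta$ is $s$-sparse, $\psi=\|\theta\|_{(s)}\le\|w\|_{(s)}+|\xi|$. If $P\{|\xi|<\psi/2\}\ge1/2$, then $\psi^2\lesssim r(p,s)$ and we are done. Otherwise $\psi^2\lesssim E\xi^2\lesssim\Lambda$, and it remains to prove that $t:=2^{-12}\psi\le\tau$. We do this by showing $G(t,m)\le m$.

\textbf{Step 1: normalization.} Condition on the event $|\xi|\ge\psi/2$. Under the conditional law, $E\cosh\ip w{w'}\le12$, and so $Ee^{|\ip w{w'}|}\le24$. Define
\[
y:=-tw/\xi=tu-t\theta/\xi.
\]
Then $y_i=a_i$ for at least $p-s$ indices, and $|\ip y{y'}|\le2^{-22}|\ip w{w'}|$. Put $\chi_i:=\sum_{k\ge1}(Ey_i^k)^2/k!$. Lemma~\ref{lem:moments} and convexity of the exponential give
\[
\sum_i\chi_i\le Ee^{\ip y{y'}}-1\le23\cdot2^{-22}\le\zeta:=2^{-17}.
\]
Let $\nu_i:=P\{y_i=a_i\}$ and $N:=\sum_{i\le s}\nu_i$. Since $\sum_i\nu_i\ge p-s$, we have
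\begin{equation}\label{eq:budget}
\sum_{i>s}(1-\nu_i)\le N.
\end{equation}

\textbf{Step 2: one-dimensional inequalities.} For even $k$ we have $Ey_i^k\ge\nu_ia_i^k$. Summing over even $k$ gives
\begin{equation}\label{eq:even}
\nu_i^2h(a_i)\le\chi_i.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mean}
\nu_ia_i\le|Ey_i|+E\big[|y_i|\mathbf 1_{\{y_i\ne a_i\}}\big]\le\chi_i^{1/2}+(1-\nu_i)^{1/2}(2\chi_i)^{1/4}.
\end{equation}
If $\nu_i>1/(mh(a_i))$, then \eqref{eq:even} gives $\nu_i\le m\chi_i$. So in every case $\nu_i\le2\min\{\frac12,1/(mh(a_i))\}+m\chi_i$. Summing over $i\le s$ and using $H(t,m)=m$, we get $N\le2m+m\zeta\le3m$.

\textbf{Step 3: indices $i>s$ with $\nu_i\ge1/2$.} By \eqref{eq:mean}, either $a_i^2\le16\chi_i$ or $a_i^4\le512(1-\nu_i)^2\chi_i$. Hence
\[
G_i\le16m\chi_i+8(1-\nu_i)^{2/3}(m\chi_i)^{1/3}.
\]
By H\"older's inequality and \eqref{eq:budget}, these indices contribute at most
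\[
16m\zeta+8(3m)^{2/3}(m\zeta)^{1/3}\le m/2.
\]

\textbf{Step 4: indices $i>s$ with $\nu_i<1/2$.} By \eqref{eq:budget}, there are at most $2N$ of them. Suppose first that $mh(a_s)\le2^{-12}$. Since $a_i^4\le a_s^4\le2h(a_s)$, each of them has $G_i\le2^{-11/3}\le1/12$. They contribute at most $6m/12=m/2$.

Suppose instead that $mh(a_s)>2^{-12}$. Then the $i$th summand of $H(t,m)$ is at least $2^{-13}/(mh(a_i))$, so $\sum_{i\le s}1/h(a_i)\le2^{13}m^2$. The Cauchy--Schwarz inequality and \eqref{eq:even} give $N^2\le2^{13}m^2\zeta=m^2/16$. Since $G_i\le1$, the contribution is at most $2N\le m/2$.

Steps 3 and 4 together give $G(t,m)\le m$.
\end{proof}

\subsubsection{Lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Since $u$ has nonnegative entries, Lemma~\ref{lem:lower}(ii) applies to $g_i=e_i$. It gives $\psi^2\gtrsim r(p,s)\ge\log2$. It remains to show $\psi\gtrsim t:=\frac12(\tau\wedge\sqrt\Lambda)$, and we may assume $t\ge48$. Note that $G(t,m)\le m=H(t,m)$.

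Define
\[
\nu_i:=\begin{cases}\min\{\frac12,1/(mh(a_i))\}&\text{if }i\le s,\\1&\text{if }i>s\text{ and }G_i=ma_i^2,\\1-G_i&\text{if }i>s\text{ and }G_i<ma_i^2.\end{cases}
\]
Let $y$ have independent coordinates, with $y_i=a_i$ with probability $\nu_i$ and $y_i=-a_i\nu_i/(1-\nu_i)$ otherwise. Then $Ey_i=0$ whenever $\nu_i<1$. We bound $Ee^{y_iy_i'}=\sum_{k\ge0}(Ey_i^k)^2/k!$ in four cases.

\textbf{Case 1:} $i\le s$. Since $\nu_i\le1/2$, we have $|Ey_i^k|\le2\nu_ia_i^k$ for $k\ge2$. Using $e^x-1-x\le2(\cosh x-1)$, we get $Ee^{y_iy_i'}\le1+8\nu_i^2h(a_i)\le\exp(8\nu_i/m)$.

\textbf{Case 2:} $i>s$ and $G_i=ma_i^2$. Then $y_i=a_i$, and $Ee^{y_iy_i'}=\exp(G_i/m)$.

\textbf{Case 3:} $i>s$ and $G_i=1<ma_i^2$. Then $y_i=0$, and $Ee^{y_iy_i'}=1$.

\textbf{Case 4:} $i>s$ and $G_i=(ma_i^4)^{1/3}<1\wedge ma_i^2$. Then $G_i^3=ma_i^4>G_ia_i^2$, so $|y_i|\le a_i/G_i\le1$. Also $Ey_i^2\le a_i^2/G_i$. Since $e^x\le1+x+x^2$ on $[-1,1]$, we get $Ee^{y_iy_i'}\le1+a_i^4/G_i^2\le\exp(G_i/m)$.

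Multiplying these bounds gives
\[
Ee^{\ip y{y'}}\le\exp\big(8H(t,m)/m+G(t,m)/m\big)\le e^9.
\]
By Lemma~\ref{lem:moments}, $(E\ip uy^2)^2\le E\ip y{y'}^2\le2e^9<144^2$. Hence $P\{|\ip uy|>24\}\le1/4$. Next,
\[
\sum_i(1-\nu_i)\le s-H(t,m)+G(t,m)\le s.
\]
By Lemma~\ref{lem:median}, $tu-y$ is $s$-sparse with probability at least $1/2$. So the event
\[
\mathcal E:=\{\|tu-y\|_0\le s,\ |\ip uy|\le24\}
\]
has probability at least $1/4$.

Take as prior the law of $\theta:=tu-y$ given $\mathcal E$. It is supported on $\Theta(p,s,t/2)$, because $\|\theta\|\ge\ip u\theta\ge t-24$. Since $t\le t^2\le\Lambda$, any two points of its support satisfy
\[
\ip\theta{\theta'}_\Sigma=\frac{t^2}\Lambda-\frac t\Lambda\ip u{y+y'}+\ip y{y'}-\Big(1-\frac1\Lambda\Big)\ip uy\ip u{y'}\le625+\ip y{y'}.
\]
Therefore $E\exp\ip\theta{\theta'}_\Sigma\le16e^{634}$, and Lemma~\ref{lem:lower}(i) gives $\psi\gtrsim t$.
\end{proof}

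\begin{proof}[Proof of Corollary~\ref{cor:power}]
In this proof constants depend on $\alpha$, and $u_i\asymp i^{-\alpha}$. Let $k:=2s$ if $\alpha>3/4$, and $k:=p\wedge2s^2$ if $\alpha<3/4$. In both cases $2s\le k\le p\wedge2s^2$. The claim is that $\tau^2\asymp t_0^2:=sk^{2\alpha-3/2}$.

Let $t=Ct_0$. Since $m(t)\le s/2$,
\[
\frac{G(t,m(t))}{m(t)}\ge\sum_{s<i\le k}\min\big\{2/s,\ (a_i^2/s)^{2/3},\ a_i^2\big\}.
\]
For $i\le k$ we have $a_i^2\gtrsim C^2sk^{-3/2}$. So for large $C$ every summand is at least $4/k$. There are at least $k/2$ summands, so $\tau\le Ct_0$.

Now let $t=ct_0$ and take $m=s/4$. For $i>s/2$ we have $a_i^4\lesssim c^4(k/s)^{4\alpha-3}/s\lesssim c^4/s$. So for small $c$, at least $s/2$ summands of $H(t,m)$ equal $1/2$, and $H(t,m)\ge m$. If $\alpha>3/4$, then
\[
G(t,m)/m\lesssim\sum_{i>s}(a_i^2/s)^{2/3}\lesssim c^{4/3}.
\]
If $\alpha<3/4$, then
\[
G(t,m)/m\lesssim\sum_{i\le k}(a_i^2/s)^{2/3}+\sum_{k<i\le p}a_i^2\lesssim c^{4/3}+c^2,
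\]
because the last sum is empty unless $k=2s^2$. For small $c$ we get $G\le m\le H$, and so $\tau\ge ct_0$.
\end{proof}

\subsection{Proof of result in Section~\ref{sec:ar}}

\begin{proof}[Proof of Theorem~\ref{thm:ar}]
Put $\ell:=s\wedge\delta^{-1}$. The claimed rate is of the order of
\[
\rho^2:=\delta\ell^2\,r(p/\ell,s/\ell)=\delta\ell s\log\big(1+\sqrt{p\ell}/s\big).
\]
We have $\|\Sigma\|\le2/\delta$ and $\delta\le1-\gamma^2\le2\delta$. The matrix $\Sigma^{-1}$ is tridiagonal, with
\begin{equation}\label{eq:precision}
(1-\gamma^2)\ip xx_\Sigma=\gamma\sum_{i=2}^p(x_i-x_{i-1})^2+\delta^2\|x\|^2+\gamma\delta(x_1^2+x_p^2).
\end{equation}

\textbf{Lower bound.} Let $L:=\lfloor\ell\rfloor\le p-1$, and take $n:=\lfloor p/(L+1)\rfloor$ consecutive blocks of length $L+1$. Let $g_i$ be the unit vector supported in block $i$ whose $j$th entry in that block is proportional to $j\wedge(L+1-j)$. The supports have size $L$ and are not adjacent, so $\ip{g_i}{g_j}_\Sigma=0$ for $i\ne j$. By \eqref{eq:precision},
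\[
\ip{g_i}{g_i}_\Sigma\lesssim(L^{-2}+\delta^2)/\delta\lesssim1/(\delta\ell^2).
\]
Apply Lemma~\ref{lem:lower}(ii) with $k:=\lfloor s/L\rfloor\wedge n$. Since $n\asymp p/\ell$ and $k\asymp s/\ell$, it gives $\psi\gtrsim\rho$.

\textbf{Upper bound.} Let $J\ge0$ be the largest integer with $2^J\le16s\wedge\delta^{-1}\wedge p$, so that $2^J\asymp\ell$. For $0\le j\le J$, let $\mathcal P_j$ be the partition of $[p]$ into $\lfloor p/2^j\rfloor$ consecutive intervals of length $2^j$, with the remainder added to the last one. Its intervals have lengths in $[2^j,2^{j+1})$. For $j\ge1$, each of them is a union of two or three intervals of $\mathcal P_{j-1}$.

Let $A_j$ be the orthogonal projection onto vectors that are constant on each interval of $\mathcal P_j$. For $1\le j\le J$, the range of $A_{j-1}-A_j$ has an orthonormal basis consisting of one or two vectors supported in each interval of $\mathcal P_j$. Let $W_j$ have these vectors as rows. Let $V$ have as rows the normalized indicators of the intervals of $\mathcal P_J$.

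If $J\ge1$, then $\gamma\ge1/2$. The Poincar\'e inequality on each interval and \eqref{eq:precision} give
\[
\|W_jx\|^2\le\|x-A_jx\|^2\le4^{j+1}\sum_{i=2}^p(x_i-x_{i-1})^2\lesssim\delta4^j\ip xx_\Sigma.
\]
That is, $\|W_j\Sigma W_j^\intercal\|\lesssim\delta4^j$. For $\theta$ as in \eqref{eq:hard}, Lemma~\ref{lem:topk} yields
\begin{equation}\label{eq:levels}
E\|W_j\theta\|_{(k)}^2\lesssim\delta4^jr(p/2^j,k),\qquad E\|V\theta\|_{(k)}^2\lesssim\delta^{-1}r(p/2^J,k).
\end{equation}

Call an interval of $\mathcal P_0\cup\dots\cup\mathcal P_J$ \emph{full} if at least an eighth of its points lie in the support of $\theta$. The maximal full intervals are disjoint, cover the support, and have total length at most $8s$. Let $Q$ be one of them, and let $\bar\theta_Q$ be the mean of $\theta$ on $Q$. The quantity $\|\theta_Q-\bar\theta_Q\mathbf 1_Q\|^2$ is the sum of the squared coordinates of the vectors $W_j\theta$ attached to subintervals of $Q$.

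If $Q\notin\mathcal P_J$, its parent is not full and is less than four times as long. So at most half of $Q$ lies in the support, and the Cauchy--Schwarz inequality gives $\|\theta_Q\|^2\le2\|\theta_Q-\bar\theta_Q\mathbf 1_Q\|^2$. If $Q\in\mathcal P_J$, then $\|\theta_Q\|^2$ equals $\|\theta_Q-\bar\theta_Q\mathbf 1_Q\|^2$ plus one squared coordinate of $V\theta$. At most $8s/2^j$ intervals of $\mathcal P_j$ lie inside maximal full intervals. With $k_j:=\lfloor16s/2^j\rfloor\ge1$, we obtain
\begin{equation}\label{eq:tree}
\psi^2=\|\theta\|^2\le2\sum_{j=1}^J\|W_j\theta\|_{(k_j)}^2+\|V\theta\|_{(k_J)}^2\mathbf 1_{\{\mathcal P_J\text{ contains a full interval}\}}.
\end{equation}
By \eqref{eq:levels}, the expectation of the sum is at most a constant times
\[
\sum_{j\le J}\delta2^js\log\big(1+\sqrt{p2^j}/s\big)\lesssim\rho^2.
\]
For the last term in \eqref{eq:tree}, the maximality of $J$ leaves three cases.

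\textbf{Case 1:} $2^J>8s$. No interval of $\mathcal P_J$ is full, so the term vanishes.

\textbf{Case 2:} $2^J>1/(2\delta)$. Then $\delta^{-1}\lesssim\delta4^J$, and \eqref{eq:levels} bounds the expectation of the term by a constant times $\rho^2$.

\textbf{Case 3:} $2^J>p/2$. Then $\mathcal P_J=\{[p]\}$, $s\asymp\ell\asymp p$, and $\rho^2\asymp\delta p^2$. The term is at most $p\bar\theta^2$, where $\bar\theta$ is the mean of all coordinates. Since $s<p$, some coordinate of $\theta$ is zero. The entries of $W_j$ are at most $2^{-(j-1)/2}$ in absolute value. Therefore
\[
|\bar\theta|\le\|\theta-A_J\theta\|_\infty\lesssim\sum_{j=1}^J2^{-j/2}\|W_j\theta\|_{(1)}.
\]
Minkowski's inequality and \eqref{eq:levels} give
\[
(E\bar\theta^2)^{1/2}\lesssim\sum_{j=1}^J\big(\delta2^j\log(1+p/2^j)\big)^{1/2}\lesssim\sqrt{\delta p}.
\]
So $E[p\bar\theta^2]\lesssim\rho^2$.

Taking expectations in \eqref{eq:tree} gives $\psi\lesssim\rho$. Theorem~\ref{thm:main} completes the proof.
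\end{proof}

\subsection{Technical lemmas}

The first lemma is known. The case $b=1/2$ is in \cite{Maurey}, and the same argument covers all $b$.

\begin{lemma}\label{lem:maurey}
If $X\sim N(\mu,I_p)$, $B$ is closed and nonempty, and $0<b<1$, then
\[
E\exp\Big(\frac b2\operatorname{dist}(X,B)^2\Big)\le P\{X\in B\}^{-b/(1-b)}.
\]
\end{lemma}

\begin{proof}
We may take $\mu=0$. Let $\phi$ be the standard Gaussian density. Put $F_1(x):=e^{b\operatorname{dist}(x,B)^2/2}\phi(x)$ and $F_2:=\mathbf 1_B\phi$. The identity
\[
(1-b)\|x\|^2+b\|y\|^2-\|(1-b)x+by\|^2=b(1-b)\|x-y\|^2
\]
shows that $F_1(x)^{1-b}F_2(y)^b\le\phi((1-b)x+by)$ for all $x,y$. The Pr\'ekopa--Leindler inequality then gives $(\int F_1)^{1-b}(\int F_2)^b\le\int\phi=1$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $x$ be a bounded random vector in $\R^n$, and let $k\ge1$ be an integer. Then $E\ip x{x'}^k\ge\sum_i(Ex_i^k)^2\ge0$. If $\|A\|\le1$, then $E\ip{Ax}{Ax'}^k\le E\ip x{x'}^k$. Finally,
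\begin{equation}\label{eq:trace}
E\ip x{x'}^2\ge(E\|x\|^2)^2/n.
\end{equation}
\end{lemma}

\begin{proof}
By independence, $E\ip x{x'}^k=\|Ex^{\otimes k}\|^2$. Keeping only the diagonal entries of the tensor gives the first claim. The second follows from $\|A^{\otimes k}\|\le1$. The third follows from the first with $k=2$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:median}
If $N$ is a sum of $p$ independent Bernoulli variables and $EN\le s$ for an integer $s\le p$, then $P\{N\le s\}\ge1/2$.
\end{lemma}

\begin{proof}
Increasing the success probabilities only decreases $P\{N\le s\}$, so we may assume $EN=s$. Jogdeo and Samuels \cite{JS} proved that when the mean of a sum of independent Bernoulli variables is an integer, it is also a median.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APV} P. Abdalla, G. Paouris, and R. Vershynin. On the geometry of Gaussian mean shift detection. arXiv:2611.14264, 2026.
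\bibitem{vBE} B. von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36, 1965.
\bibitem{Baraud} Y. Baraud. Non-asymptotic minimax rates of testing in signal detection. \emph{Bernoulli} 8, 2002.
\bibitem{CMS} J. Chhor, R. Mukherjee, and S. Sen. Sparse signal detection in heteroscedastic Gaussian sequence models: sharp minimax rates. \emph{Bernoulli} 30, 2024.
\bibitem{CCT} O. Collier, L. Comminges, and A. B. Tsybakov. Minimax estimation of linear and quadratic functionals on sparsity classes. \emph{Ann. Statist.} 45, 2017.
\bibitem{EMPW} F. Enikeeva, A. Munk, M. Pohlmann, and F. Werner. Bump detection in the presence of dependency: does it ease or does it load? \emph{Bernoulli} 26, 2020.
\bibitem{HJ} P. Hall and J. Jin. Innovated higher criticism for detecting sparse signals in correlated noise. \emph{Ann. Statist.} 38, 2010.
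\bibitem{IS} Yu. I. Ingster and I. A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.
\bibitem{JS} K. Jogdeo and S. M. Samuels. Monotone convergence of binomial probabilities and a generalization of Ramanujan's equation. \emph{Ann. Math. Statist.} 39, 1968.
\bibitem{KG} S. Kotekal and C. Gao. Minimax rates for sparse signal detection under correlation. arXiv:2110.12966, 2021.
\bibitem{LGS} H. Liu, C. Gao, and R. J. Samworth. Minimax rates in sparse, high-dimensional change point detection. \emph{Ann. Statist.} 49, 2021.
\bibitem{LHV} J. Liu, R. van Handel, and S. Verd\'u. Second-order converses via reverse hypercontractivity. arXiv:1812.10129, 2018.
\bibitem{Maurey} B. Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1, 1991.
\bibitem{PWB} A. Perry, A. S. Wein, and A. S. Bandeira. Statistical limits of spiked tensor models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
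\bibitem{PW} Y. Polyanskiy and Y. Wu. Dualizing Le Cam's method for functional estimation. arXiv:1902.05616, 2019.
\bibitem{TP} A. M. Tillmann and M. E. Pfetsch. The computational complexity of the restricted isometry property, the nullspace property, and related concepts in compressed sensing. \emph{IEEE Trans. Inform. Theory} 60, 2014.
\bibitem{Tsy} A. B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.
\bibitem{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.
\bibitem{WYT} Y. Wang, P. Yang, and A. B. Tsybakov. Minimax estimation of functionals in sparse vector model with correlated observations. arXiv:2407.14778, 2024.
\end{thebibliography}

\end{document}
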